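\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Generating simple groups subject to arbitrary relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study generation of finite simple groups by elements that must satisfy prescribed relations. We prove that any $d-2$ relations can be imposed on $d$ generators of $A_n$ once $n$ is large, and likewise for classical groups of large dimension over any finite field. More generally, a finitely presented group maps onto all these simple groups whenever the first Betti numbers of its finite-index subgroups grow linearly with the index. This covers every finitely presented residually finite group with positive first $\ell^2$-Betti number. As an application, we can prescribe the orders $m_1,\dots,m_r$ of any $r$ words in the $d$ generators, provided that $\sum 1/m_j<d-1$ and that these orders occur together in some finite group.
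\end{abstract}

\maketitle

\section{Introduction}

Let $w_1,\dots,w_r$ be words in $d$ letters, and let $m_1,\dots,m_r$ be positive integers. If $n$ is large, does $A_n$ have $d$ generators at which each $w_j$ has order exactly $m_j$? Taking $m_j=1$ amounts to imposing the relation $w_j=1$.

There are two evident reasons why the answer might be no. First, the conditions may be inconsistent, so that no finite group satisfies them. Second, there may be too many of them. A random permutation has order $m$ with probability $(n!)^{-1/m+o(1)}$, so naively we expect about $(n!)^\mu$ solutions up to conjugacy, where
\[
  \mu=d-1-\sum_{j=1}^r \frac1{m_j}.
\]
When $\mu\leq0$ there may indeed be no generating solution. For instance, the relations $x^2=y^3=(xy)^6=1$ define a solvable group.

We will show that the answer is yes whenever the conditions are consistent and $\mu>0$, whatever the words may be. The underlying result concerns the first Betti number $b_1(H)=\dim (H^{\mathrm{ab}}\otimes\Q)$. For a finitely presented group $G$, let $G_i$ be the intersection of all subgroups of index at most $i$, and put
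\[
  \beta(G)=\lim_{i\to\infty}\frac{b_1(G_i)}{|G:G_i|}.
\]
L\"uck~\cite{luck} proved that this limit exists, and that it is the first $\ell^2$-Betti number of $G$ if $G$ is residually finite. By the \emph{finite simple groups of large rank} we mean the groups $A_n$ with $n\geq n_0$ and the simple classical groups of dimension at least $n_0$ over all finite fields, where $n_0$ depends on the given data.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely presented group with $\beta(G)>0$.
\begin{enumerate}
\item $G$ maps onto every finite simple group of large rank, and onto $\SL_n(\Z)$ for all large $n$.
\item There is $\eps>0$ such that, for all large $n$, there are at least $(n!)^\eps$ subgroups of index $n$ on whose cosets $G$ acts as $A_n$.
\end{enumerate}
If $G$ is residually finite and has no nontrivial finite normal subgroup, then the maps in \textup{(1)} can be taken injective on any finite set given in advance.
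\end{theorem}

Two special cases indicate the scope of the theorem.

\begin{corollary}\label{cor:main}
Conclusions \textup{(1)} and \textup{(2)} hold for
\begin{itemize}
\item every finitely presented residually finite group with positive first $\ell^2$-Betti number;
\item every group with a presentation on $d$ generators and at most $d-2$ relators, and every group containing such a group with finite index.
\end{itemize}
\end{corollary}

With no relations at all, Dixon~\cite{dixon} showed that almost all pairs generate $A_n$. Eberhard and Garzoni~\cite{eg} studied the same question for generators with prescribed cycle types or orders. They point out that their method needs the generators to be independent, which rules out a relation such as $(xy)^7=1$. The main results that allow such relations concern Fuchsian groups. Higman conjectured that every finitely generated non-elementary Fuchsian group maps onto all large alternating groups. After work of Conder~\cite{conder} and others, this was proved by Everitt~\cite{everitt}. Liebeck and Shalev gave a probabilistic proof~\cite{ls1}, and treated quotients of Lie type when the genus is at least $2$, or at least $3$ in the non-oriented case~\cite{ls2}. Lucchini, Tamburini and Wilson~\cite{ltw} showed that the $(2,3,7)$ triangle group maps onto $\SL_n(q)$ and $\SL_n(\Z)$ for $n\geq287$. Alternating quotients of free groups and right-angled Coxeter groups were constructed by Wilton~\cite{wilton} and Buran~\cite{buran}; see also~\cite{ckw} on simple quotients of unbounded rank.

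All these arguments use the particular form of the relations, for instance through explicit diagrams or the Frobenius character formula. For arbitrary relations, the known conclusion is that the group is \emph{large}: some finite-index subgroup maps onto a nonabelian free group. Baumslag and Pride~\cite{bp} proved this for $d$ generators and $d-2$ relators. Lackenby~\cite{lackenby} proved it for finitely presented, virtually residually-$p$ groups with positive first $\ell^2$-Betti number. However, a large group need not have any nonabelian simple quotient. We know of no earlier proof that every group with $d$ generators and $d-2$ relators has even one nonabelian finite simple quotient.

Our opening question is answered by the following application.

\begin{theorem}\label{thm:orders}
Assume that $\sum_j 1/m_j<d-1$, and that some finite group contains a $d$-tuple at which each $w_j$ has order $m_j$. Then every finite simple group of large rank is generated by such a $d$-tuple.
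\end{theorem}

For two generators of given orders and one further word, consistency is automatic.

\begin{corollary}\label{cor:triangle}
Assume $1/m_1+1/m_2+1/m_3<1$, and let $w$ be a cyclically reduced word of length at least $2$ in the free product $\langle x\mid x^{m_1}\rangle*\langle y\mid y^{m_2}\rangle$. Then every finite simple group of large rank has generators $x,y$ of orders $m_1,m_2$ such that $w(x,y)$ has order $m_3$.
\end{corollary}

Thus Higman's conjecture holds because of the inequality $\mu>0$, and the planar geometry of Fuchsian groups is not needed. We do not, however, describe a uniformly random solution, as Liebeck and Shalev do in the Fuchsian case. Nor do we obtain the heuristic exponent $\mu$ in Theorem~\ref{thm:main}(2).

\subsection{Notation and conventions}

Throughout, $G$ has a fixed finite presentation with generating set $\Sigma$ of size $d$. Groups act on the right, and $h^g=g^{-1}hg$. We write $\fpr(g,X)$ for the proportion of points of a finite $G$-set $X$ fixed by $g$.

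Two standard facts will be used without comment. Two nontrivial normal subgroups of a nonabelian free group never commute. A set of $3$-cycles whose supports form a connected hypergraph generates the group of all finitary even permutations of the union of the supports.

\subsection{Plan of the paper}

Section~\ref{sec:sharp} gives examples showing that the hypotheses cannot be dropped. One of them shows that the main obstacle is imprimitivity.

The proof of Theorem~\ref{thm:main} rests on \emph{handles}, which are places where permutation representations can be cut open and reglued without violating the relations. In Section~\ref{sec:handles} we find a primitive action of $G$ containing three disjoint copies of one handle. The action is affine, and the handles are found by a dimension count. In Section~\ref{sec:quotients} we show that one such action is enough: gluing many copies of it in a chain gives all the required quotients. Theorem~\ref{thm:orders} and the corollaries are deduced in Section~\ref{sec:orders}. The classification of finite simple groups is not used.

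\section{Sharpness of the hypotheses}\label{sec:sharp}

\subsection{Too many relations}

The $d-1$ relations $x_2=\dots=x_d=1$ define a cyclic group. A triangle group with $1/m_1+1/m_2+1/m_3\geq1$ is finite or solvable. So the inequalities in Corollary~\ref{cor:main}, Theorem~\ref{thm:orders} and Corollary~\ref{cor:triangle} cannot be relaxed.

\subsection{Small rank}

The $(2,3,7)$ triangle group has $\beta=1/42$, but it maps onto $\PSL_2(q)$ only if $q$ is a prime or the cube of a prime~\cite{macbeath}. So large rank cannot be replaced by large order.

The threshold must also depend on the words, even when there is just one relation. Given a nonabelian finite simple group $S$, the free group $F_d$ maps onto the direct product of all its quotients isomorphic to $S$. Hence some word is nontrivial at every generating $d$-tuple of $S$ (compare~\cite{abert}).

\subsection{Finite presentation and residual finiteness}

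L\"uck and Osin~\cite{lo} constructed finitely generated residually finite $p$-groups with positive first $\ell^2$-Betti number. A free product of two infinite finitely presented simple groups also has positive first $\ell^2$-Betti number. None of these groups has a nonabelian finite simple quotient.

\subsection{Large groups}

The wreath product $F_2\wr C_2$ is finitely presented and large, and it has at least $(n!)^{1/2-o(1)}$ subgroups of index $n$ for even $n$. Yet it has no nonabelian simple quotient. In such a quotient the images of the two copies of $F_2$ would be conjugate, would commute, and would together generate, which is impossible. The many actions coming from $F_2$ all preserve a system of two blocks.

\section{Primitive actions with handles}\label{sec:handles}

The \emph{diagram} of a $G$-set $X$ has an edge $x\to xs$ labelled $s$ for each $x\in X$ and $s\in\Sigma$. A path may traverse this edge backwards, in which case it reads $s^{-1}$. A \emph{relator path} is a path that spells a defining relator; it is necessarily closed. If the edges carry weights, a reversed edge has the opposite weight, and the weight of a path is the sum of the weights of its edges.

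A \emph{handle} is a finite subgraph $B$ of the diagram of some $G$-set, with integer weights $\omega(e)$ on its edges, such that
\begin{enumerate}
\item[(H1)] every relator path that uses an edge of nonzero weight lies in $B$ and has weight zero;
\item[(H2)] the edges of weight zero connect all the vertices of $B$;
\item[(H3)] the weights have greatest common divisor $1$.
\end{enumerate}
A \emph{copy} of $B$ in $X$ is a label-preserving embedding $\varphi$ of $B$ in the diagram of $X$. Its image is again a handle, since a path is determined by its word and any one of its steps. A \emph{hub} is a finite primitive $G$-set containing three vertex-disjoint copies of one handle.

Let $\bar G=G/\bigcap_i G_i$, and let $E$ be the set of $g\in G$ whose normal closure in $\bar G$ is finite. In this section we assume $\beta=\beta(G)>0$ and prove the following.

\begin{theorem}\label{thm:hub}
For every finite set $P\subset G\setminus E$ there is a hub on which each element of $P$ acts nontrivially.
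\end{theorem}

\subsection{Counting cocycles}

A \emph{cocycle} on $X$ is a rational weighting of the edges for which all relator paths have weight zero. Let $z(X)$ be the dimension of the space of cocycles. Filling in the relator paths gives a cover of the presentation complex, so
\begin{equation}\label{eq:z}
  z(H\backslash G)=|G:H|-1+b_1(H)
\end{equation}
for $H$ of finite index. We need L\"uck's approximation theorem~\cite{luck} in the following form, and we recall his proof.

\begin{lemma}\label{lem:luck}
For every $\eta>0$ there are real numbers $c_g$ \textup{($g\in G$)}, only finitely many nonzero, such that every nonempty finite $G$-set $X$ satisfies
\[
  \Big|\frac{z(X)}{|X|}-\sum_g c_g\fpr(g,X)\Big|\leq\eta .
\]
\end{lemma}

\begin{proof}
Let $\delta$ be the integer matrix that takes an edge weighting to the weights of the relator paths, and let $D=\delta^T\delta$. Then $z(X)=\dim\ker D$. The matrix $D$ represents a fixed $d\times d$ matrix over $\Z G$. Therefore its eigenvalues lie in $[0,C]$ for a constant $C\geq2$, and $|X|^{-1}\tr(1-D/C)^j$ is a fixed finite linear combination of the numbers $\fpr(g,X)$.

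The product of the nonzero eigenvalues is a positive integer. So for $0<\lambda<1$, at most $d|X|\log C/\log(1/\lambda)$ of them are smaller than $\lambda$. Hence
\[
  0\leq\frac{\tr(1-D/C)^j-z(X)}{|X|}\leq\frac{d\log C}{\log(1/\lambda)}+d(1-\lambda/C)^j .
\]
Take $\lambda$ small and then $j$ large.
\end{proof}

\subsection{Affine actions}

For a normal subgroup $N$ of finite index, write $M(N)=N^{\mathrm{ab}}\otimes\Q$. This is a semisimple module for $Q=G/N$. It is a subquotient of the edge space $\Q[Q]^d$ of the diagram of $Q$. Thus for any normal subgroup $\Psi$ of $Q$ the fixed space satisfies
\begin{equation}\label{eq:fixed}
  \dim M(N)^\Psi\leq d|Q|/|\Psi| .
\end{equation}

\begin{lemma}\label{lem:radical}
The image $\Phi$ of $E$ in $\bar G$ is a finite normal subgroup. For large $i$, it embeds in $G/G_i$ and acts trivially on $M(G_i)$. The subgroups $N_i=G_iE$ satisfy
\[
  \bigcap_i N_i=E,\qquad \liminf_{i\to\infty} \frac{b_1(N_i)}{|G:N_i|}\geq\beta .
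\]
If $P\subset G\setminus E$ is finite and $i$ is large, then $M(N_i)$ has an irreducible summand on which each element of $P$ acts nontrivially.
\end{lemma}

\begin{proof}
The group $G/[G_i,G_i]$ is residually finite, so $G_i$ has the same abelianization as its image $\bar G_i$ in $\bar G$. In particular $\bar G$ is infinite. Let $\Psi$ be a finite normal subgroup of $\bar G$. For large $i$ we have $\Psi\cap\bar G_i=1$, so $\Psi$ embeds in $G/G_i$ and centralizes $\bar G_i$. It then acts trivially on $M(G_i)$, and \eqref{eq:fixed} gives $|\Psi|\leq d/\beta$. Therefore $\bar G$ has a largest finite normal subgroup, and this is $\Phi$.

Since $\Phi$ is finite, $\bigcap N_i=E$. For large $i$ the group $N_i$ maps onto $\bar G_i\times\Phi$, so $b_1(N_i)\geq b_1(G_i)$.

If $g\notin E$, then the normal closure of $g$ in $G/E$ is infinite, so the order of its normal closure in $G/N_i$ tends to infinity. By \eqref{eq:fixed}, the fixed spaces of these normal closures, for $g\in P$, do not span $M(N_i)$ when $i$ is large. Hence some irreducible summand lies in none of them.
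\end{proof}

\begin{lemma}\label{lem:affine}
Let $P\subset G\setminus E$ be finite. Some virtually abelian quotient of $G$ has finite primitive actions $V$ of unbounded degree, with each element of $P$ acting nontrivially, such that $z(V)\geq(1+\beta/2)|V|$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:luck} with $\eta=\beta/8$, and add to $P$ every $g\notin E$ with $c_g\neq0$. Fix $N=N_i$ and an irreducible summand $M$ of $M(N)$ as in Lemma~\ref{lem:radical}.

The projection $\pi\colon N\to M$ is $G$-equivariant. Since $H^2(G/N,M)=0$, it extends to a map $\pi\colon G\to M$ with $\pi(gh)=\pi(g)^h+\pi(h)$. The set $\pi(G)$ is a finite union of cosets of $\pi(N)$, so it generates a $G$-invariant lattice $\Lambda$ in which $\pi(N)$ has finite index. Let $G$ act on $\Lambda$ by
\[
  v\mapsto v^g+\pi(g).
\]
Then $N$ acts by translations, so the image of $G$ is virtually abelian, and in particular residually finite. It follows that $E$ acts as a finite group of translations, that is, trivially.

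Let $p$ be a large prime and $V_p$ an irreducible quotient of the module $\Lambda/p\Lambda$. The affine action descends to $V_p$, and $N$ induces all translations. So the action is primitive, of degree at least $p$.

For $g\in P$, the submodule of $\Lambda$ generated by the vectors $v^g-v$ is nonzero. It therefore has finite index, and maps onto $V_p$ for large $p$. Thus the linear part of $g$ is nontrivial on $V_p$, and $\fpr(g,V_p)\leq1/p$.

Consequently, whenever $c_g\neq0$, both $\fpr(g,V_p)$ and $\fpr(g,G/N_j)$ tend to $1_E(g)$ as $p,j\to\infty$. Lemma~\ref{lem:luck} and \eqref{eq:z} give
\[
  \liminf_{p\to\infty}\frac{z(V_p)}{|V_p|}\geq\liminf_{j\to\infty}\frac{z(G/N_j)}{|G:N_j|}-2\eta\geq1+\frac{3\beta}4 .\qedhere
\]
\end{proof}

\subsection{Cocycles of bounded support}

These actions are primitive, but they are very poor expanders. This lets us localize their cocycles. Counting arguments of this kind go back to Baumslag and Pride~\cite{bp} and were developed by Lackenby~\cite{lackenby}.

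\begin{proof}[Proof of Theorem~\ref{thm:hub}]
Let $V$ be as in Lemma~\ref{lem:affine}, with $|V|$ large, and fix a small $\eta>0$. The action factors through a fixed virtually abelian group, so the size of a ball in the diagram is bounded by a fixed polynomial in its radius. Hence every nonempty induced subgraph has a ball of bounded radius whose size grows by a factor of at most $1+\eta$ when the radius is increased by $1$. Remove such balls one after another. This partitions $V$ into connected pieces of bounded size, with at most $2d\eta|V|$ edges between different pieces. The bound on the size depends on $\eta$ but not on $V$.

Call an edge \emph{marginal} if it joins two pieces, or if it lies on a relator path containing such an edge. There are $O(\eta|V|)$ marginal edges. Choose a spanning tree in each piece. If $\eta$ is small, the cocycles that vanish on the trees and on the marginal edges form a space of dimension at least
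\[
  z(V)-|V|-O(\eta|V|)\geq\beta|V|/4 .
\]
The pieces are bounded, so the number of pieces on which one of these cocycles is nonzero tends to infinity with $|V|$.

Restrict such a cocycle to such a piece, and scale it to take coprime integer values. The result is a handle, because a relator path through a non-marginal edge stays within one piece. There are boundedly many isomorphism types of labelled pieces, so three of these pieces are isomorphic. The handle on the first then has copies on the other two.
\end{proof}

\section{Alternating and classical quotients}\label{sec:quotients}

In this section we assume only that $G$ has a hub $Y$, with disjoint copies $\varphi_1,\varphi_2,\varphi_3$ of a handle $B$.

\subsection{Locally generated groups}

We treat all the target groups at once. Let $\Omega=\Omega^1\sqcup\dots\sqcup\Omega^c$ be a set with $n_i$ points of \emph{colour} $i$, and let $A=\prod_i\Alt(\Omega^i)$. A group $\Gamma\geq A$ has \emph{type} $(m;n_1,\dots,n_c)$ if it is perfect and $\Gamma=\langle A,L\rangle$, where $L$ is generated by $m$ elements and there is a set $W\subset\Omega$ of size at most $m$ such that, for $\sigma\in A$,
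\begin{itemize}
\item $L$ commutes with $\sigma$ if $\sigma$ fixes $W$ pointwise;
\item $L$ commutes with $L^\sigma$ if $W\sigma\cap W=\emptyset$.
\end{itemize}

\begin{theorem}\label{thm:quotients}
Fix $c$, $m$, and a finite set $P$ of elements of $G$ acting nontrivially on $Y$. If $n_1,\dots,n_c$ are large enough, then $G$ maps onto every group of type $(m;n_1,\dots,n_c)$, with no element of $P$ mapping into the centre.
\end{theorem}

For example, $A_n$ has type $(1;n)$ with $L=1$, and $\SL_n(\Z)$ has type $(2;n)$ with $L=\SL_2(\Z)$. A second colour is needed only for orthogonal groups of minus type.

\begin{lemma}\label{lem:classical}
A finite simple classical group of large dimension $n$ is $\Gamma/Z(\Gamma)$ for some $\Gamma$ of type $(28;n_1)$ or $(28;n_1,n_2)$, with each $n_i\geq n/5$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the corresponding quasisimple group $\SL$, $\mathrm{SU}$, $\mathrm{Sp}$ or $\mathrm{O}'$ on the natural module. Decompose the module as a direct sum, orthogonal if there is a form, as follows.
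\begin{itemize}
\item In the linear case use the lines of any basis.
\item In the unitary and odd-dimensional orthogonal cases use the lines of an orthonormal basis. In the latter case we may assume odd characteristic and rescale the form.
\item In the symplectic and plus-type cases use hyperbolic planes.
\item In the minus-type case use hyperbolic planes and an odd number of anisotropic planes, about half of each.
\end{itemize}
Let $\Omega$ be the set of summands, coloured by isometry type. After identifying summands of the same colour we get an action of $A$ by isometries, and $A\leq\Gamma$ because $A$ is perfect.

Let $W$ contain $14$ summands of each colour, and let $L$ be the subgroup of $\Gamma$ that preserves their sum and acts trivially on all other summands. The commutation conditions are clear. The group $L$ is a quasisimple classical group, so it is $2$-generated~\cite{steinberg}.

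It remains to check that $\Gamma=\langle A,L\rangle$. In the linear case this follows by using elementary matrices. Otherwise, any four summands of one colour span a sum of hyperbolic planes. Grouping the summands in fours leaves at most six over, and we split their sum into hyperbolic planes and an anisotropic part. The root subgroups for this decomposition generate $\Gamma$~\cite{carter}. Each involves at most two hyperbolic planes and the anisotropic part, hence at most $14$ summands. So each lies in an $A$-conjugate of $L$.
\end{proof}

Let $\Gamma$ have type $(m;n_1,\dots,n_c)$. For $Z\subset\Omega$, let $A_Z$ be the group of elements of $A$ supported in $Z$. Let $\Gamma_Z$ be generated by $A_Z$ and the groups $L^\sigma$ with $\sigma\in A$ and $W\sigma\subset Z$. Then $\Gamma_Z^\sigma=\Gamma_{Z\sigma}$, and $\Gamma_Z$ commutes with $\Gamma_{Z'}$ if $Z\cap Z'=\emptyset$. Moreover,
\begin{equation}\label{eq:local}
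  \gamma^\sigma=\gamma^{\sigma'}\quad\text{if $\gamma\in\Gamma_Z$ and $\sigma,\sigma'\in A$ agree on $Z$.}
\end{equation}

\begin{lemma}\label{lem:t}
Suppose the $n_i$ are large in terms of $m$, and $Z$ has $(2m+2)m$ points of each colour. Then there is $t\in\Gamma_Z$ such that $\Gamma=\langle A,t\rangle$ and $t\in\langle A_Z,tA_Zt^{-1}\rangle$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_m$ generate $L$. A \emph{position} is a colour-preserving injection $\iota\colon W\to\Omega$. It extends to some $\sigma\in A$, and $g_j[\iota]=g_j^\sigma$ is well defined by \eqref{eq:local}. Choose positions $\iota_j,\iota'_j$ ($1\leq j\leq m$) and $\lambda,\lambda'$ with disjoint images in $Z$, and put
\[
  t=\prod_{j=1}^m g_j[\iota_j]\,g_j[\iota'_j]^{-1}.
\]
Any three of these positions are permuted cyclically by an element of $A_Z$ fixing the rest. If $\sigma$ induces the cycle $(\iota_j\ \lambda\ \lambda')$, then
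\[
  t\sigma^{-1}t^{-1}\sigma=g_j[\iota_j]\,g_j[\lambda]^{-1}.
\]
Conjugating by $(\lambda\ \iota'_j\ \lambda')$ gives the $j$th factor of $t$. Thus $t\in\langle A_Z,tA_Zt^{-1}\rangle$.

It also follows that $\Gamma_0=\langle A,t\rangle$ is generated by the $3$-cycles of $A$ and all the elements $g_j[\iota]g_j[\iota']^{-1}$ with $\iota,\iota'$ disjoint. Each of these generators commutes with $g_j[\kappa]$ for some position $\kappa$ disjoint from $W$. So $g_j^{\pm1}$ conjugates it in the same way as $(g_jg_j[\kappa]^{-1})^{\pm1}\in\Gamma_0$. Hence $\Gamma_0$ is normal in $\Gamma$. Modulo $\Gamma_0$ we have $g_j\equiv g_j[\kappa]$, and $g_j[\kappa]$ commutes with $L$. Therefore $\Gamma/\Gamma_0$ is abelian, and so trivial.
\end{proof}

\subsection{Twisting along handles}

The next lemma is an abstract version of Higman's composition of coset diagrams~\cite{conder,everitt} and of its matrix analogue in~\cite{ltw}. It is also a discrete form of bending~\cite{jm}.

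\begin{lemma}\label{lem:twist}
Let $\rho$ be a homomorphism from $G$ to any group. Let $t_v$ \textup{($v\in B$)} be commuting elements of that group such that $t_v^{\rho(s)}=t_{v'}$ for each edge $v\to v'$ of $B$ labelled $s$. Then there is a homomorphism $\tilde\rho$ with
\[
  \tilde\rho(s)=\Big(\prod_{e}t_{e^-}^{\omega(e)}\Big)\rho(s)\qquad(s\in\Sigma),
\]
where $e$ runs over the edges of $B$ labelled $s$ and $e^-$ is the initial vertex of $e$.
\end{lemma}

\begin{proof}
The same formula holds for $s^{-1}$ with the reversed edges. So for a word $x_1\cdots x_l$ with prefixes $p_j=x_1\cdots x_{j-1}$,
\begin{equation}\label{eq:expand}
  \tilde\rho(x_1)\cdots\tilde\rho(x_l)
  =\Big(\prod_{j=1}^l\ \prod_{e\text{ reading }x_j}\rho(p_j)\,t_{e^-}^{\omega(e)}\rho(p_j)^{-1}\Big)\rho(x_1\cdots x_l).
\end{equation}
Suppose the word is a relator. By (H1), a pair $(j,e)$ with $\omega(e)\neq0$ is the $j$th step of a path in $B$ spelling the word, starting at $v$ say. The corresponding factor equals $t_v^{\omega(e)}$. The factors belonging to one path have exponents summing to its weight, which is zero.
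\end{proof}

We call $\tilde\rho$ the \emph{twist} of $\rho$ by $(t_v)$. For example, if $\varphi,\varphi'$ are disjoint copies of $B$ in a $G$-set, we may take $t_v$ to be the transposition $(\varphi(v)\ \varphi'(v))$. We call this \emph{crossing} the two copies. It redirects each edge of odd weight into the other copy, and changes no other edge.

\subsection{Isolating a $3$-cycle}

Let $F$ be the free group on $a,b$. For $w\in F$ and $y\in Y$, write $w_y$ for the element of $F^Y$ with $w$ in coordinate $y$ and $1$ elsewhere. Twist the inclusion $G\to F^Y\rtimes G$ by $t_v=a_{\varphi_1(v)}b_{\varphi_2(v)}$, and write the result as $g\mapsto\psi(g)g$.

Concretely, mark each edge $\varphi_1(e)$ with $a^{\omega(e)}$, each edge $\varphi_2(e)$ with $b^{\omega(e)}$, and all other edges with $1$. The coordinate $\psi_y(g)$ is the product of the marks along a path from $y$ spelling $g$. By (H2) the edges marked $1$ connect $Y$. So by (H3), $\psi_y$ restricts to a surjective homomorphism from the stabilizer of $y$ to $F$.

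Let $N_Y$ be the kernel of the action on $Y$. Then
\begin{equation}\label{eq:conj}
  \psi_{yg}(h^g)=\psi_y(h)^{\psi_y(g)}\qquad(h\in N_Y,\ g\in G).
\end{equation}
The following argument resembles the usual analysis of subdirect products of simple groups.

\begin{lemma}\label{lem:isolate}
Let $N\leq N_Y$ be normal in $G$, with $\psi(N)\neq1$. Then $\psi(N)\geq R^Y$ for some nontrivial normal subgroup $R$ of $F$.
\end{lemma}

\begin{proof}
Define the support of $h\in N_Y$ to be $\{y:\psi_y(h)\neq1\}$, and let $T$ be a nonempty support of least size. There is a closed path in $B$ of nonzero weight, based at $v$ and spelling $g$, say. Some positive power of $g$ lies in $N_Y$, and its support contains $\varphi_1(v)$ but not $\varphi_3(v)$. Thus $T\neq Y$.

Suppose $y\in T\cap Tg$ for some $g\in G$. The elements supported in $T$ form a normal subgroup of $N_Y$, and so do those supported in $Tg$. By \eqref{eq:conj}, both have nontrivial image in the nonabelian free group $\psi_y(N_Y)$. These images do not commute, so some commutator has nonempty support contained in $T\cap Tg$. By minimality $Tg=T$. Hence $T$ is a block, and by primitivity $T=\{y\}$ for some $y$.

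Let $R_0$ be the image under $\psi_y$ of the group of elements supported in $\{y\}$. By \eqref{eq:conj}, both $R_0$ and $\psi_y(N)$ are nontrivial normal subgroups of $F$. Put $R=[R_0,\psi_y(N)]$. Then $w_y\in\psi(N)$ for all $w\in R$, and \eqref{eq:conj} gives the same in every other coordinate.
\end{proof}

We have no control over $R$, but the next lemma shows that none is needed. Let $\tilde K$ consist of one copy of $\Z$ of each colour $1,\dots,c$, and let $\alpha$ be the shift $j\mapsto j+1$ on $\tilde K$. Recall that the normal closure of $b$ in $F$ contains $F'$ and is free on the elements $b_{(j)}=a^{-j}ba^j$.

\begin{lemma}\label{lem:three}
Let $R$ be a nontrivial normal subgroup of $F$. There are words $u_1,\dots,u_c\in R\cap F''$ and a finitary permutation $\tau_0$ of $\tilde K$, preserving each colour and even on each, such that $u_i(\alpha,\tau_0)$ is the $3$-cycle $(0\ 1\ 2)$ of colour $i$.
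\end{lemma}

\begin{proof}
Take $1\neq w\in R\cap F''$, and write it as a word in the $b_{(j)}$ with $|j|\leq\ell$. Free groups are residually finite, so this word is nontrivial at some even permutations $\sigma_j$ of a finite set $T$. We may take $T\subset(2\ell+1)\Z$. Let $\sigma=\prod_j\alpha^j\sigma_j\alpha^{-j}$, a permutation of $\Z$ whose factors have disjoint supports. For $|j|\leq\ell$, the conjugate $\alpha^{-j}\sigma\alpha^j$ acts on $T$ as $\sigma_j$. So $w(\alpha,\sigma)$ is nontrivial on $T$.

Choose distinct odd primes $p_1,\dots,p_c$ not dividing the order of $\sigma$. Let $\tau_0$ act on colour $i$ as $\sigma$ times a cycle $(j+1\ \cdots\ j+p_i)$ far from $T$. Then $w(\alpha,\tau_0)$ is nontrivial on every colour.

Some power of $\tau_0$ is the $p_i$-cycle alone. The shifts of this cycle generate the finitary alternating group $\Alt_i$ of colour $i$, so $\Alt_i\leq\langle\alpha,\tau_0\rangle$. The image of $R\cap F''$ is a normal subgroup of $\langle\alpha,\tau_0\rangle$ that does not centralize the simple normal subgroup $\Alt_i$. It therefore contains $\Alt_i$.
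\end{proof}

\subsection{A chain of hubs}

\begin{proposition}\label{prop:chain}
Let $\Delta^1,\dots,\Delta^c$ be finite $G$-sets in which every orbit contains a copy of $B$. Assume $G$ acts by even permutations on each $Y\sqcup\Delta^i$. Then the conclusion of Theorem~\ref{thm:quotients} holds for
\[
  n_i=k_i|Y|+|\Delta^i|
\]
whenever $k_1,\dots,k_c$ are odd and large enough.
\end{proposition}

\begin{proof}
Throughout, ``bounded'' and ``large'' are uniform in $\Gamma$. Let $K^i=\Z/k_i\Z$ and $K=K^1\sqcup\dots\sqcup K^c$, and identify
\[
  \Omega^i=(Y\times K^i)\sqcup\Delta^i .
\]
We call $j$ the \emph{level} of the point $(y,j)$. Letting $G$ act trivially on $K$ gives a homomorphism $\rho_0\colon G\to A$.

By \eqref{eq:local}, the commuting subgroups $\Gamma_{\{y\}\times K}$ can all be identified with a single group $\Gamma_K\geq A_K$. We write $\gamma_y$ for the copy of $\gamma\in\Gamma_K$ at $y$, so that $\gamma_y^{\rho_0(g)}=\gamma_{yg}$. We will twist $\rho_0$ three times.

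\emph{Step 1: joining the levels.} Let $\alpha$ be the shift on $K$, which lies in $A_K$ because the $k_i$ are odd. Let $\rho_1$ be the twist of $\rho_0$ by $t_v=\alpha_{\varphi_1(v)}$. Under $\rho_1$, an edge above $\varphi_1(e)$ changes the level by $\omega(e)$, and all other edges are as before. In particular $\varphi_2(B)\times\{j\}$ and $\varphi_3(B)\times\{j\}$ are still copies of $B$.

Call an edge of $\rho_1$ in $Y\times K$ \emph{safe} unless it is an edge of nonzero weight in one of these copies. By (H2) and (H3), the safe edges connect each $Y\times K^i$.

\emph{Step 2: attaching the remaining points.} For each colour $i$, put $\kappa=(k_i-1)/2$ and cross the following pairs of copies:
\begin{itemize}
\item $\varphi_2(B)\times\{\kappa\}$ with $\varphi_3(B)\times\{\kappa\}$;
\item for each $l$, a copy in the $l$th orbit of $\Delta^i$ with $\varphi_3(B)\times\{\kappa+l\}$;
\item if the number of pairs so far is odd, $\varphi_2(B)\times\{\kappa-1\}$ with $\varphi_3(B)\times\{\kappa-1\}$.
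\end{itemize}
This gives a homomorphism $\rho_2\colon G\to A$. The safe edges are unchanged. By (H2) each orbit of $\Delta^i$ stays connected, and an edge of odd weight joins it to $Y\times K^i$. So $\rho_2$ is transitive on each $\Omega^i$.

Let $N$ be the normal subgroup of all $g\in G$ such that $\rho_1(g)=\rho_2(g)=1$ whenever the $k_i$ are large enough. It acts trivially on $Y$ and on each $\Delta^i$. We claim that $\psi(N)\neq1$.

Let $N_*$ be the kernel of the action on $Y\sqcup\Delta^1\sqcup\dots\sqcup\Delta^c$. Then $\psi_y(N_*)$ has finite index in $F$, so there is $g\in[N_*,N_*]$ with $\psi_y(g)\neq1$. The group $\rho_1(N_*)$ acts by shifts on each $\{y\}\times K^i$, so it is abelian and $\rho_1(g)=1$. The diagrams of $\rho_1$ and $\rho_2$ differ in boundedly many edges, so $\rho_2(g)$ moves boundedly many points. Hence a fixed positive power of $g$ lies in $N$. Since $F$ is torsion-free, the claim follows.

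\emph{Step 3: inserting the local generator.} Apply Lemma~\ref{lem:isolate} to $N$ to get $R$, and then Lemma~\ref{lem:three} to get $\tau_0$ and $u_1,\dots,u_c$. Choose $\ell$ so that each $u_i$ is a word in the $b_{(j)}$ with $|j|\leq\ell$. Choose $Z\subset\tilde K$ with $(2m+2)m$ points of each colour, at distance more than $2\ell$ from each other and from the support of $\tau_0$. Finally choose $h\geq\max|\omega(e)|$ so that the set $J$ of points $j\in\tilde K$ with $|j|\leq h$ contains $Z$ and the support of $\tau_0$. None of these choices depends on $\Gamma$ or on the $k_i$.

For large $k_i$ we regard $J$ as a subset of $K$. Take $t\in\Gamma_Z\leq\Gamma_K$ from Lemma~\ref{lem:t}, and put $\tau=t\tau_0$. The conjugates $t^{\alpha^j}$ with $|j|\leq\ell$ commute with each other and with all the conjugates $\tau_0^{\alpha^j}$ with $|j|\leq\ell$. Since $u_i\in F''$, its exponent sum in each $b_{(j)}$ is zero. Therefore
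\begin{equation}\label{eq:three}
  u_i(\alpha,\tau)=u_i(\alpha,\tau_0)=(0\ 1\ 2)\in\Alt(K^i).
\end{equation}
Let $\rho\colon G\to\Gamma$ be the twist of $\rho_2$ by $t_v=\tau_{\varphi_2(v)}$. The hypothesis of Lemma~\ref{lem:twist} holds by \eqref{eq:local}, because the copies $\varphi_2(B)\times\{j\}$ with $j\in J$ are intact. We will show that $H=\rho(G)$ is all of $\Gamma$.

\emph{Step 4: recovering the local generator.} Fix $w\in R$ and $y\in Y$. We claim that $w(\alpha,\tau)_y\in H$ if the $k_i$ are large. Choose $g\in N$ with $\psi(g)=w_y$.

Let $\rho'$ be the twist of $\rho_1$ by the same elements $\tau_{\varphi_2(v)}$. This is the composite of our map $G\to F^Y\rtimes G$ with the map to $\Gamma$ given by $\rho_0$ and the substitution $a\mapsto\alpha$, $b\mapsto\tau$. Hence $\rho'(g)=w(\alpha,\tau)_y$.

Now expand both $\rho(g)$ and $\rho'(g)$ by \eqref{eq:expand}, using a fixed word for $g$. A path of bounded length from $Y\times J$ cannot reach any of the crossings. So $\rho_1(p)^{-1}$ and $\rho_2(p)^{-1}$ agree on $Y\times J$ for each prefix $p$, and by \eqref{eq:local} the two expansions agree factor by factor. Since also $\rho_1(g)=\rho_2(g)=1$, we get $\rho(g)=\rho'(g)$. This proves the claim.

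Apply the claim to the finitely many words $u_i^{a^j}$ and $bu_i^{a^j}b^{-1}$ with $-h\leq j\leq h-2$. By \eqref{eq:three}, $H$ contains the copies at each $y$ of $A_J$ and of $\tau A_J\tau^{-1}=tA_Jt^{-1}$. By Lemma~\ref{lem:t} it contains each $t_y$, and hence each $\tau_y$. We can now undo the last twist, so $\rho_2(G)\leq H$.

\emph{Step 5: recovering $A$.} Fix a colour $i$. Consider the equivalence relation on $\Omega^i$ generated by the supports of the $3$-cycles in $H$. It is invariant under $\rho_2(G)$. Let $f$ be the quotient map, and put $f_0(y)=f(y,0)$.

By Step 4, $f(y,j)=f_0(y)$ for $|j|\leq h$. An edge from level $0$ ends at such a level, so $f_0$ is a map of $G$-sets. The equation $f(y,j)=f_0(y)$ therefore propagates along safe edges, and holds on all of $Y\times K^i$.

Take an edge $v\to v'$ of $B$ with odd weight and label $s$. The first crossing in Step 2 makes $\rho_2(s)$ send $(\varphi_2(v),\kappa)$ to $(\varphi_3(v'),\kappa)$. Therefore
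\[
  f_0(\varphi_2(v'))=f_0(\varphi_2(v))s=f_0(\varphi_3(v')).
\]
So $f_0$ is not injective, and by primitivity it is constant. Thus one equivalence class is invariant under $\rho_2(G)$, and by transitivity it is all of $\Omega^i$. It follows that $\Alt(\Omega^i)\leq H$ for each $i$, and so $H\geq\langle A,t_y\rangle=\Gamma$.

Finally let $g\in P$, and choose $y$ with $yg\neq y$. Let $\sigma$ be a $3$-cycle on $\{y\}\times K^1$ supported at levels near $k_1/3$. By \eqref{eq:expand}, $\rho(g)\rho_2(g)^{-1}$ involves only bounded levels, so it commutes with $\sigma$. Hence $\sigma^{\rho(g)}=\sigma^{\rho_2(g)}$, which is supported in $\{yg\}\times K^1$. So $\rho(g)$ is not central.
\end{proof}

\subsection{Arbitrary degree}

So far the only actions known to contain $B$ have degree divisible by $|Y|$. Acting on subsets removes this restriction.

\begin{lemma}\label{lem:coprime}
There are finitely many finite transitive $G$-sets, each containing a copy of $B$ and each acted on by even permutations, whose sizes have greatest common divisor $1$.
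\end{lemma}

\begin{proof}
Apply the construction above with $c=1$, $\Delta^1=Y$, $L=1$ and $k_1=6^j-1$ for a large $j$. We obtain a surjection $G\to A_n$ with $n=6^j|Y|$. Its diagram retains at least $6^j-3$ of the disjoint copies of $B$ lying above $\varphi_3(B)$.

Let $p$ be a prime and $q$ the largest power of $p$ dividing $n$, possibly $1$. Then $q\leq3^j|Y|\leq6^j-3$, so we may choose disjoint copies $\chi_1,\dots,\chi_q$ of $B$. The map
\[
  v\mapsto\{\chi_1(v),\dots,\chi_q(v)\}
\]
is a copy of $B$ in the action on $q$-subsets. This action is transitive, and it is even because $A_n$ is perfect. Its degree satisfies $\binom nq\equiv n/q\not\equiv0\pmod p$. Only finitely many values of $q$ arise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotients}]
For each residue class modulo $2|Y|$, fix a disjoint union $U$ of copies of the $G$-sets in Lemma~\ref{lem:coprime} with $|U|$ in that class. Then $\Delta=Y\sqcup U$ satisfies the hypotheses of Proposition~\ref{prop:chain}. As $k$ runs over large odd integers,
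\[
  k|Y|+|\Delta|=(k+1)|Y|+|U|
\]
runs over all large integers in the class. So finitely many applications of the proposition cover all large $n_1,\dots,n_c$.
\end{proof}

Theorems~\ref{thm:hub} and \ref{thm:quotients} and Lemma~\ref{lem:classical} prove Theorem~\ref{thm:main}(1). They also show that any given finite subset of $G\setminus E$ can be kept out of the kernel. This gives the last sentence of Theorem~\ref{thm:main}, since in that case $E=1$.

\subsection{The number of alternating quotients}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(2)}]
We repeat the proof of Proposition~\ref{prop:chain} with $c=1$ and $L=1$, writing $k=k_1$. Let $I$ be the set of multiples of an integer $D$ in $[k/8,k/4]$, and let $\theta$ be an even involution of $I$. In Step 2, also cross $\varphi_3(B)\times\{j\}$ with $\varphi_3(B)\times\{j'\}$ for each transposition $(j\ j')$ of $\theta$. Define $N$ by requiring $\rho_1(g)=\rho_2(g)=1$ for all $\theta$ whenever $D$ and $k$ are large enough.

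Let $g\in[N_*,N_*]$, and let $D$ and $k$ be large in terms of $g$. A point moved by $\rho_2(g)$ lies within bounded distance of a crossing. These points fall into $\rho_2(g)$-invariant sets of bounded size: one for each transposition of $\theta$, and one for the original crossings. So a fixed power of $g$ again lies in $N$. The safe edges are still unchanged. Hence the rest of the proof applies as it stands, once we fix $D$ large enough for the finitely many elements of $N$ used in Step 4.

Each $\theta$ thus gives a surjection $G\to A_n$, and different $\theta$ give different diagrams. The edges common to all these diagrams connect $\Omega$. So an isomorphism between two of them that fixes a chosen base point must be the identity. Therefore the stabilizers of the base point are all distinct. Since $|I|$ is at least a constant times $n$, there are at least $(n!)^\eps$ choices of $\theta$. As before, finitely many choices of $\Delta^1$ cover all large $n$.
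\end{proof}

\section{Words with given orders}\label{sec:orders}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In the first case $\beta(G)$ is the first $\ell^2$-Betti number, by~\cite{luck}. In the second, let $H\leq G$ be the finite-index subgroup with the given presentation. Computing the Euler characteristic of a cover of its presentation complex gives $b_1(G_i)>|H:G_i|$ whenever $G_i\leq H$. Hence $\beta(G)\geq1/|G:H|$.
\end{proof}

For Theorem~\ref{thm:orders} we must also prevent the orders of the words from dropping in the quotient. This comes down to identifying $E$.

\begin{lemma}\label{lem:mu}
Under the hypotheses of Theorem~\ref{thm:orders}, the group
\[
  G=\langle x_1,\dots,x_d\mid w_1^{m_1},\dots,w_r^{m_r}\rangle
\]
satisfies $\beta(G)\geq\mu$ and $E=\bigcap_iG_i$.
\end{lemma}

\begin{proof}
Let $Q=G/G_i$ with $i$ large. By hypothesis each $w_j$ has order exactly $m_j$ in $Q$. By semisimplicity, the cycle space of the diagram of $Q$ is isomorphic to $\Q\oplus\Q[Q]^{d-1}$. The module $M(G_i)$ is its quotient by the span of the relator paths.

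The paths spelling $w_j^{m_j}$ are the translates of one cycle, which is fixed by $w_j$. So their span is a quotient of the permutation module $\Pi_j$ on the cosets of $\langle w_j\rangle$, of dimension $|Q|/m_j$. This gives $b_1(G_i)\geq\mu|Q|$, and hence $\beta(G)\geq\mu>0$.

Now let $\Phi\leq Q$ be as in Lemma~\ref{lem:radical}, and repeat the count modulo $\Phi$-fixed vectors. The fixed space has codimension exactly $(1-1/|\Phi|)|Q|$ in $\Q[Q]$, and at most $(1-1/|\Phi|)|Q|/m_j$ in $\Pi_j$. So its codimension in $M(G_i)$ is at least $\mu(1-1/|\Phi|)|Q|$. But $\Phi$ acts trivially on $M(G_i)$. Hence $\Phi=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}]
Let $P$ be the set of elements $w_j^l$ with $0<l<m_j$. These survive in a finite quotient of $G$, so $P\cap E=\emptyset$ by Lemma~\ref{lem:mu}. Therefore $G$ maps onto every finite simple group of large rank with no element of $P$ in the kernel. The images of $x_1,\dots,x_d$ form the required tuple.
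\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:triangle}]
Baumslag, Morgan and Shalen~\cite{bms} proved that, for any such word $w$ and any $m_1,m_2,m_3\geq2$, there are $x,y\in\PSL_2(\mathbf C)$ such that $x$, $y$ and $w(x,y)$ have orders $m_1$, $m_2$ and $m_3$. Finitely generated linear groups are residually finite, so the same orders occur in a finite group. Now apply Theorem~\ref{thm:orders} to the words $x$, $y$, $w$.
\end{proof}

\end{document}
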